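\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eb{\mathrm e_b}
\def\GS{\mathcal G}
\def\TS{\mathcal T}
\def\CV{\mathcal V}
\def\oU{\mathsf U}
\def\oF{\mathsf F}
\def\oM{\mathsf M}
\def\oT{\mathsf T}
\def\oA{\mathsf A}
\def\oR{\mathsf R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li}

\title[On the spectrum of pseudo-Anosov maps]{On the spectrum of pseudo-Anosov maps in quantum Teichm\"uller theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In the quantum Teichm\"uller theory of any punctured surface, the unitary operator of a pseudo-Anosov mapping class is shown to have a trace and a discrete spectrum of resonances. As $b\to0$, the moduli of the trace and of the leading resonance are both asymptotic to positive multiples of $\exp(-V/2\pi b^2)$, where $V$ is the hyperbolic volume of the mapping torus. This proves the volume conjecture for these traces for all pseudo-Anosov classes, with no assumption on triangulations.
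\end{abstract}
\maketitle

\section{Introduction}

Quantum Teichm\"uller theory \cite{FC,K1} attaches to a punctured surface and a parameter $b$ a projective unitary representation of the mapping class group. It is meant to be the two-dimensional part of Chern--Simons theory with a non-compact gauge group. One of its original aims was to produce invariants of three-manifolds that see hyperbolic geometry, in the spirit of the volume conjecture \cite{K3}. Kashaev \cite{K2} diagonalized the operator of a Dehn twist and found continuous spectrum. For a pseudo-Anosov class $\varphi$, the trace of the operator $\oU_\varphi$ is expected to be the partition function of the mapping torus $M_\varphi$, with asymptotics governed by the hyperbolic volume.

This expectation was formulated by Terashima and Yamazaki \cite{TY1,TY2}, see also \cite{DG,CEZ}. For the once-punctured torus they found the volume as a critical value in a formal integral for the trace. The rigorous results concern state integrals on triangulated three-manifolds \cite{AK,KLV}. Their volume asymptotics have been obtained for geometric triangulations \cite{BGP,BW,LMSWY,W}, and such triangulations exist \cite{Ge}. However, $\oU_\varphi$ is a product of flips, so it corresponds to a layered triangulation. This can be chosen geometric for the once-punctured torus \cite{Gu}, but in general even the veering layered triangulation is typically not geometric \cite{FTW}. Independence of the triangulation is left open in \cite{LMSWY,W}.

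Here we treat every pseudo-Anosov class of every punctured surface. Theorem~\ref{th:res} shows that $\Tr\oU_\varphi$ exists as an absolutely convergent integral. It is the sum of a sequence of resonances $\lambda_0,\lambda_1,\dots$, which describe the matrix elements of $\oU_\varphi^n$ for large $n$. Theorem~\ref{th:vol}, the main result, implies
\[
\lim_{b\to0}2\pi b^2\log|\Tr\oU_\varphi|=\lim_{b\to0}2\pi b^2\log|\lambda_0|=-\Vol(M_\varphi).
\]

The proof does not compare triangulations of the rigid manifold $M_\varphi$. We write matrix elements of $\oU_\varphi^n$ as state integrals of convex polyhedra in quasi-Fuchsian manifolds, which can be deformed. At the Fuchsian end of the deformation the formula is evident. At the other end, for large $n$, the polyhedron contains almost $n$ periods of the canonical decomposition of the cyclic cover of $M_\varphi$.

Several ideas are borrowed. Resonances are constructed with an escape function, as in \cite{FR}, and with coherent state estimates of the kind used in \cite{CGNR}. Following a canonical decomposition \cite{EP} through quasi-Fuchsian space goes back to J\o rgensen, see \cite{ASWY}. Manifolds with ideal polyhedral boundary were studied in \cite{Sch}, and regular triangulations of canonical cells were used for the 3D index in \cite{GHRS}.

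Sections~\ref{s:dilog}--\ref{s:rep} set up the quantum dilogarithm, the weight of a tetrahedron and the representation. Section~\ref{s:res} states both theorems and proves the first. Sections~\ref{s:poly} and~\ref{s:hull} study state integrals of polyhedra under deformation. Section~\ref{s:mat} relates them to $\oU_\varphi^n$, and section~\ref{s:limit} takes the limit $b\to0$.

\section{Quantum dilogarithm}\label{s:dilog}

We take $b>0$. In this section, in the definition of the representation and in Theorem~\ref{th:res}, the case $|b|=1$, $\Re b>0$ is also allowed. Put $Q=b+b^{-1}$ and $c_b=iQ/2$. Faddeev's function
\[
\eb(z)=\exp\Big(\frac14\int_{\R+i0}\frac{e^{-2izw}\,dw}{\sinh(wb)\sinh(w/b)\,w}\Big)
\]
is holomorphic and has no zeros for $|\Im z|<Q/2$. The double sine function is
\[
S(s)=\eb(z)\,e^{-i\pi z^2/2+i\pi(1+2c_b^2)/12},\qquad z=c_b-is.
\]
We use the following known properties, see \cite{FKV,K2,KLV}.
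\begin{description}
\item[unitarity and inversion] $\overline{\eb(z)}=1/\eb(\bar z)$ and $S(s)S(Q-s)=1$.
\item[growth] with $t_+=\max(t,0)$, and uniformly for $|\eta|\le\eta_0<Q/2$,
\begin{equation}\label{e:growth}
|\eb(t+i\eta)|\asymp e^{-2\pi\eta t_+}.
\end{equation}
\item[Ramanujan integral] for $s_1+s_2+s_3=Q$ and $\Re s_j>0$,
\begin{equation}\label{e:ram}
\int_\R\frac{\eb(x+i(Q-s_1)/2)}{\eb(x-i(Q-s_1)/2)}\,e^{2\pi s_2x}dx=S(s_1)S(s_2)S(s_3).
\end{equation}
\item[beta integral] for $\sum_{j=1}^3(a_j+a_j')=Q$ and $\Re a_j,\Re a'_j>0$,
\begin{equation}\label{e:beta}
\int_\R\prod_jS(a_j-it)S(a_j'+it)\,dt=\prod_{j,k}S(a_j+a_k').
\end{equation}
\item[quasi-classical limit] as $b\to0$, uniformly for $|\Im z|\le\pi-\delta$ \cite{BGP,BW},
\begin{equation}\label{e:qc}
\log|\eb(z/2\pi b)|=\frac{\Im\Li_2(-e^z)}{2\pi b^2}+O(b^2).
\end{equation}
The error is harmonic, so its derivatives are $O(b^2)$ too.
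\end{description}

\subsection{Coherent states}
The vectors $g_z(t)=2^{d/4}e^{-\pi|t-x|^2+2\pi iy\cdot t}$ of $L^2(\R^d)$, where $z=(x,y)\in\R^{2d}$, satisfy $\int|g_z\rangle\langle g_z|\,dz=1$.

On any real vector space, let $\GS$ be the space of functions which, for some $\delta>0$, extend holomorphically to $|\Im t|<\delta$ and are $O(e^{-\delta|t|})$ there. It is stable under tensor products, restriction to subspaces, integration along subspaces and Fourier transforms. A function $f$ is in $\GS$ exactly when $\langle g_z,f\rangle$ decays exponentially: shift the contour in one direction, and use the resolution of the identity in the other. The dual $\GS'$ consists of the functionals whose values on $g_z$ are $O(e^{\epsilon|z|})$ for all $\epsilon>0$. The Weyl symbol of $|g_z\rangle\langle g_w|$ is again a Gaussian wave packet, so the passage from kernels of operators to Weyl symbols preserves $\GS$ and $\GS'$.

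\begin{definition}
An operator $\oU$ \emph{follows} a bi-Lipschitz map $\chi$ of $\R^{2d}$ if $|\langle g_w,\oU g_z\rangle|\le Ce^{-\delta|w-\chi(z)|}$ for some $C,\delta>0$.
\end{definition}
Such operators preserve $\GS$, and a product follows the composition of the maps. A metaplectic operator follows its linear symplectic map.

\begin{proposition}\label{p:follow}
Multiplication by $\eb(t)^{\pm1}$ follows $(x,y)\mapsto(x,y\pm x_+)$.
\end{proposition}
\begin{proof}
For $w=(x',y')$ the matrix element is
\[
\sqrt2\int e^{-\pi(t-x)^2-\pi(t-x')^2+2\pi it(y-y')}\eb(t)^{\pm1}dt .
\]
Shift $t$ by a small fixed $i\eta$ of either sign. By \eqref{e:growth} and $|t_+-x_+|\le|t-x|$, the integral is $O(e^{-|x-x'|}e^{-2\pi\eta(y\pm x_+-y')})$.
\end{proof}

\section{The tetrahedral weight}\label{s:weight}

Attach a real variable $\ell_e$ to each edge of a tetrahedron, and let $u_1,u_2,u_3$ be the sums over the pairs of opposite edges. A \emph{gauge transformation} adds $t_v+t_{v'}$ to the variable of the edge $vv'$. The quantities $x=u_2-u_3$ and $\eta=u_1-u_3$ are coordinates modulo gauge. Define the symmetric function
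\[
J(u_1,u_2,u_3)=\int S(s_1)S(s_2)S(s_3)\,e^{-2\pi\sum s_ju_j}\,d\Im s_1\,d\Im s_2 ,
\]
where $s_1+s_2+s_3=Q$ and the $\Re s_j>0$ are fixed. It is a Fourier transform of the weight of \cite{KLV}, and plays the role of the ideal $6j$-symbol of \cite{LMSWY}. For angles $\alpha_j>0$ with sum $\pi$, put
\[
W=e^{2Q\sum\alpha_ju_j}J,\qquad \psi(x)=\eb\big(x+iQ(\pi-\alpha_1)/2\pi\big)\,e^{Q\alpha_2x}.
\]
By \eqref{e:growth}, $\psi\in\GS$. Take $\Re s_j=Q\alpha_j/\pi$ and apply Fourier inversion to \eqref{e:ram}. This gives
\begin{equation}\label{e:wig}
W=\int_\R\psi(x-r/2)\,\overline{\psi(x+r/2)}\,e^{2\pi ir\eta}\,dr .
\end{equation}
It also shows that the integrand of $J$ decays exponentially, so $J$ does not depend on the contour. Thus $W$ is the Wigner function of $\psi$. It is real, lies in $\GS(\R^2)$, and has positive integral.

\begin{proposition}\label{p:pent}
With $(i,j,k)$ running over the cyclic permutations of $(1,2,3)$,
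\[
\int_\R e^{4\pi Qy}\prod J(y+C_i,A_j+B_k,A_k+B_j)\,dy=J(A+C)\,J(B+C)
\]
for all $A,B,C\in\R^3$, and the integral converges absolutely.
\end{proposition}
\begin{proof}
Choose angles for the three factors so that those at $y$ add up to $2\pi$. The integrand is then a product of three functions $W$ and a factor independent of $y$, which gives convergence. Call the integration variables of the $i$-th factor $(Q-a_i-a_i',a_i,a_i')$. Integration over $y$ imposes $\sum(a_i+a_i')=Q$, and the exponent becomes
\[
-2\pi\sum\big[(a_i+a_k')(A_j+C_j)+(a_k+a_i')(B_j+C_j)\big].
\]
The six sums $a_i+a_k'$ with $i\ne k$ determine $(a,a')$ up to opposite imaginary shifts of $a$ and $a'$, and this change of variables is unimodular. By \eqref{e:beta} and inversion, the integral over the shift is $\prod_{i\ne k}S(a_i+a_k')$.
\end{proof}

Consider a quadrilateral with consecutive sides $1,2,3,4$ and diagonals $e,e'$. Put $u_1=\ell_e+\ell_{e'}$, $u_2=\ell_1+\ell_3$, $u_3=\ell_2+\ell_4$. The \emph{flip} is the operator
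\begin{equation}\label{e:flip}
(\oF f)(\ell_{e'})=\int_\R e^{2\pi Qu_1}J(u_1,u_2,u_3)f(\ell_e)\,d\ell_e .
\end{equation}
Letting $\alpha\to(\pi,0,0)$ in \eqref{e:wig}, we see that $\oF$ is the Fourier multiplier
\begin{equation}\label{e:mult}
\eb(x-r/2)/\eb(x+r/2)
\end{equation}
in the variable $\ell_e$, followed by the substitution $\ell_e=u_3-\ell_{e'}$. So $\oF$ extends to a unitary operator, given by \eqref{e:flip} whenever $f\in L^2$ and the integral converges absolutely. It commutes with gauge transformations and preserves $\GS$, by Proposition~\ref{p:follow}. Its kernel is real and symmetric, so $\oF^2=1$. Flips in quadrilaterals with disjoint interiors commute, and Proposition~\ref{p:pent} is the pentagon relation. These are all the relations between flips \cite{Pe}. Hence a product of flips between two triangulations of a polygon or a surface depends only on the two triangulations.

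\section{The mapping class group representation}\label{s:rep}

Let $\Sigma$ be an oriented surface of genus $g$ with $p\ge1$ punctures, where $d=3g-3+p\ge1$. For an ideal triangulation $\tau$ with edge set $E(\tau)$, let $\TS_\tau$ be $\R^{E(\tau)}$ modulo gauge. This is Teichm\"uller space, with Penner's $\lambda$-lengths $e^{2\pi b\ell_e}$ as coordinates, and the Weil--Petersson form is constant on it \cite{Pe}.

Quantize the linear functions on $\TS_\tau$ irreducibly in $L^2(\R^d)$. The normalization is $[\hat y,\hat x]=(2\pi i)^{-1}\partial y/\partial\ell_e$, where $x=u_2-u_3$ is the shear coordinate of $e$. The flip of $e$ is represented by $\eb(\hat x)^{-1}$, followed by the metaplectic operator of the substitution $\ell_e=u_3-\ell_{e'}$. A mapping class $\varphi$ is a sequence of flips followed by a relabelling of edges, and so gives a unitary operator $\oU_\varphi$, defined up to a phase. This is the representation of \cite{FC,K1} for a surface with cusps, with the spurious degrees of freedom of \cite{K1,K2} removed. We need two facts about it.

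First, conjugation by $\eb(\hat x)^{-1}$ multiplies the kernel of an operator at the point $(x+r/2,x-r/2)$ by \eqref{e:mult}. Hence conjugation by $\oU_\varphi$ acts on Weyl symbols, which are functions on $\TS_\tau$, by the corresponding product $\oF_\varphi$ of flips \eqref{e:flip} and the relabelling.

Second, by Proposition~\ref{p:follow} the operator of a flip follows the map given by $\ell_e+\ell_{e'}=\max(u_2,u_3)$. Intersection numbers with edges identify $\TS_\tau$ with the space of compactly supported measured laminations, and these maps are the changes of coordinates \cite{PP}. Hence $\oU_\varphi$ follows the action $\chi$ of $\varphi$ on laminations.

\section{Resonances of a pseudo-Anosov map}\label{s:res}

\subsection{Multiplicities}
A \emph{semigroup} will mean a family of compact operators $\oM_n$, $n\ge m$, with $\oM_n\oM_{n'}=\oM_{n+n'}$. On the generalized eigenspaces of $\oM_m$ with nonzero eigenvalues we have $\oM_n=(\oM_{m+1}\oM_m^{-1})^n$. The eigenvalues $\mu$, eigenvectors and spectral projections $\Pi_\mu$ of the semigroup are those of $\oM_{m+1}\oM_m^{-1}$.

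Suppose that $B_n(\xi,\xi')=\langle a(\xi),\oM_{n-n_0}a'(\xi')\rangle$ for large $n$, where $\xi,\xi'$ range over any sets. For every $r>0$ we have $B_n=\sum_{|\mu|\ge r}B_n^\mu+O(r^n)$, where $B^\mu_n$ is $\mu^n$ times a polynomial in $n$. These terms are determined by the sequence $B$. The \emph{multiplicity of $\mu$ in $B$} is the rank of the matrix $B^\mu_{i+j}(\xi,\xi')$ with rows $(i,\xi)$ and columns $(j,\xi')$.

\begin{proposition}\label{p:mult}
This multiplicity is at most the rank of $\Pi_\mu$. They are equal if no $\mu$-eigenvector is annihilated by all $a(\xi)$, and no $\mu$-eigenvector of the transposed semigroup is annihilated by all $a'(\xi')$.
\end{proposition}
\begin{proof}
The matrix factors through the range of $\Pi_\mu$. The vectors of this range killed by all rows form an invariant subspace, which is zero if it contains no eigenvector. The same holds for the columns.
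\end{proof}

\subsection{The spectrum and the volume}

\begin{theorem}\label{th:res}
Let $\varphi$ be pseudo-Anosov and $\oU=\oU_\varphi$. The integrals
\[
\Tr\oU^n=\int\langle g_z,\oU^ng_z\rangle\,dz,\qquad n\ge1,
\]
converge absolutely. There is a family of nonzero numbers $\lambda_j$, the \emph{resonances}, with $\sum|\lambda_j|<\infty$ and $\Tr\oU^n=\sum_j\lambda_j^n$. For $f,f'\in\GS$ and $r>0$,
\[
\langle f,\oU^nf'\rangle=\sum_{|\lambda_j|\ge r}p_j(n)\lambda_j^n+O(r^n)
\]
with polynomials $p_j$ depending on $f,f'$. The resonances are exactly the numbers occurring in these expansions, counted with multiplicity. Up to a common phase they depend only on $b$ and the conjugacy class of $\varphi$.
\end{theorem}

\begin{proof}
Let $\nu_\pm$ be the invariant laminations, $\chi\nu_\pm=a^{\pm1}\nu_\pm$ with $a>1$. The function $\Phi(z)=i(z,\nu_-)-i(z,\nu_+)$ is continuous and homogeneous. Since $\nu_\pm$ fill $\Sigma$,
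\[
\Phi(\chi z)-\Phi(z)=(a-1)\,i(z,\nu_-)+(1-a^{-1})\,i(z,\nu_+)\ge c|z|
\]
with $c>0$. Approximating on the unit sphere, we may make $\Phi$ Lipschitz and keep the inequality. Since $\oU$ follows $\chi$, for all small $\epsilon>0$ the kernel
\[
\oM(w,z)=e^{-\epsilon\Phi(w)}\langle g_w,\oU g_z\rangle e^{\epsilon\Phi(z)}
\]
is $O(e^{-\epsilon c|z|-\delta|w-\chi z|/2})$. So it decays exponentially in both variables.

Let $\mathsf P$ be the same kernel with $\oU$ replaced by $1$. It has Gaussian decay off the diagonal. For small $c'>0$, the operator $\oM=(\mathsf Pe^{-c'|z|})(e^{c'|z|}\oM)$ on $L^2(\R^{2d})$ is a product of two Hilbert--Schmidt operators. Hence it has trace class, and $\Tr\oM^n$ is the integral in the statement. Let the $\lambda_j$ be its nonzero eigenvalues; Lidskii's theorem gives the trace formula.

For $f,f'\in\GS$ and $\epsilon$ small enough,
\[
\langle f,\oU^nf'\rangle=\big\langle e^{\epsilon\Phi}\langle g_\cdot,f\rangle,\ \oM^ne^{-\epsilon\Phi}\langle g_\cdot,f'\rangle\big\rangle ,
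\]
which gives the expansion. A vector $v$ in the range of $\oM$ satisfies $\mathsf Pv=v$, so pairing it with $f=g_w$ gives $e^{\epsilon\Phi(w)}v(w)$. The same holds for the transpose. By Proposition~\ref{p:mult} every eigenvalue occurs with its full multiplicity. Changes of triangulation and mapping classes preserve $\GS$, which gives the last assertion.
\end{proof}

The functions $e^{\epsilon\Phi}v$, with $v$ in the range of $\Pi_\lambda$, are spanned by the $\lambda$-terms in the expansion of $w\mapsto\langle g_w,\oU^ng_z\rangle$. So they do not depend on $\epsilon$, and they define elements of $\GS'$. We call them, and their analogues for the transpose, \emph{resonant states}.

\begin{theorem}\label{th:vol}
Let $\varphi$ be pseudo-Anosov, and let $V$ be the hyperbolic volume of $M_\varphi$. For small $b>0$ there is a unique resonance $\lambda_0$ of largest modulus, and it is simple. The limits
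\[
\lim_{b\to0}e^{V/2\pi b^2}\,|\Tr\oU_\varphi|,\qquad \lim_{b\to0}e^{V/2\pi b^2}\,|\lambda_0|
\]
exist, and are finite and positive.
\end{theorem}
The proof occupies the next four sections.

\section{Weights of ideal polyhedra}\label{s:poly}

Let $K$ be a finite complex of ideal tetrahedra in a hyperbolic manifold, in which every component of every vertex link has boundary. Write $\alpha_e$ for the total dihedral angle at a boundary edge. Define two functions of the boundary variables:
\begin{equation}\label{e:JK}
J_K=\int\prod_\Delta J_\Delta\prod_{e\ \mathrm{interior}}e^{4\pi Q\ell_e}d\ell_e,\qquad W_K=J_K\prod_{e\subset\partial K}e^{2Q\alpha_e\ell_e}.
\end{equation}
The first depends only on the combinatorics of $K$. The second is the integral of $\prod_\Delta W_\Delta$, because interior edges have angle $2\pi$.

Let $G(K)$ be the space of $\ell$ which are pure gauge on each cell. Then $\prod W_\Delta$ lies in $\GS(\R^{E(K)}/G(K))$. An element of $G(K)$ is given by a number for each component of each link, so it is determined by its boundary values. Therefore \eqref{e:JK} converges absolutely, and $W_K\in\GS$ modulo $G(K)$.

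Attaching a tetrahedron along one face multiplies $W_K$ by a nonzero analytic function. Attaching it along two faces, so as to enclose their common edge, applies the nowhere vanishing Fourier multiplier in \eqref{e:wig}. \emph{Both operations are injective on $\GS$.}

Represent ideal points by vectors $v$ on the light cone of $\R^{3,1}$, and give them real heights $w(v)$. A linear form $h$ is \emph{supporting} if $h(v)\ge w(v)$ for all vertices. The convex hull of the vertices where equality holds is a \emph{cell}. For a convex ideal polyhedron the cells form a \emph{regular subdivision}.

Let $P$ be a convex ideal polyhedron and $P'$ a small perturbation of it, with a regular triangulation. Fix a point $o$ inside $P$ and off all planes through three vertices. Order the tetrahedra by increasing $h(o)$. If the plane of a face separates $\Delta$ from $o$, the neighbour across that face comes earlier, since the difference of the two forms changes sign along the plane. Call $\Delta$ \emph{thin} if its vertices are coplanar in $P$. Exactly two faces of a thin $\Delta$ are turned to $o$. It is the last tetrahedron around their common edge and the first around the opposite edge. So, in this order, attaching a thin tetrahedron applies the integral \eqref{e:flip}.

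\begin{proposition}\label{p:poly}
To each convex ideal polyhedron $P$ and each triangulation $\sigma$ of its faces one can assign a function $J_{P,\sigma}$ with the following properties.

\textup{(a)} The corresponding functions $W_{P,\sigma}$ lie in $\GS$ modulo gauge and are related by flips. Hence \eqref{e:JK} extends to complexes of polyhedra, and does not depend on the diagonals chosen in interior faces.

\textup{(b)} Let $P'$ be sufficiently close to $P$, possibly equal to it, with any regular subdivision. For each face $F$ of $P$, let $\sigma_F$ be a subdivision of the polygon $F$ made of $2$-cells of $P'$. Let $K$ be the complex enclosed by the $\sigma_F$. Then $J_K=J_{P,\sigma}$ for every $\sigma$ refining them.
\end{proposition}

\begin{proof}
Fix a vertex $v$. If $\sigma$ is the fan from $v$ on each face containing $v$, let $J_{P,\sigma}$ be the weight of the cone from $v$ over the other faces. By Proposition~\ref{p:pent}, a flip in one of those other faces carries one cone weight to another. So flips extend the definition consistently to all $\sigma$. They are real and unitary, which gives (a).

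For (b), suppose first that $P'$ is in general position and the subdivision $X$ is a triangulation. There are finitely many combinatorial types, so we may assume that ours occurs arbitrarily close to $P$. A tetrahedron lying just beyond a triangle with vertices in $F$ has its fourth vertex in $F$. Hence $X$ arises from $K$ by attaching thin tetrahedra lying in faces of $P$. In the same way, the cone triangulation $X_v$ of $P'$ arises from a cone triangulation of $P$, so $J_{X_v}=J_{P,\partial P'}$.

Regular triangulations of $P'$ are connected by $2$--$3$ moves \cite[Chapter 5]{DRS}. By Proposition~\ref{p:pent} and Fubini's theorem, $J_X=J_{X_v}$. Now remove the attached tetrahedra from $X$ one at a time. At each stage, with boundary $\sigma'$, the function $J_{P,\sigma'}$ multiplied by the angle factors of $P'$ still lies in $\GS$, since these angles are close to those of $P$. Attachment is injective on $\GS$, so the equality descends to $K$.

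If $P'$ is not in general position, perturb it further; the tetrahedra of $K$ remain cells. The case $P'=P$ shows that the weight of a polyhedron is that of any regular triangulation of it. So the case of a general subdivision follows by refining it.
\end{proof}

\section{Canonical decompositions of convex hulls}\label{s:hull}

\subsection{Configurations}
Let $\Gamma=\pi_1\Sigma$ act on $\mathbb H^3$ discretely and faithfully, with exactly the peripheral elements parabolic. Let $\Lambda$ be the limit set and $\Omega$ its complement.

\begin{definition}
A \emph{configuration} $\CV$ is such an action together with an invariant set of vertices. The vertices are all the cusps, each with an equivariantly chosen light cone vector, and finitely many orbits of \emph{auxiliary} points, at least one in each component of $\Omega$. We require:
\begin{enumerate}
\item[(i)] the convex hull of $\Lambda$ lies within bounded distance of the horoballs of the cusps;
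\item[(ii)] the closure of an open round disc free of vertices meets $\Lambda$ only in cusps.
\end{enumerate}
\end{definition}

Let $N$ be the convex hull of the vertices. At a cusp we use a coordinate $\zeta$ in which the cusp is $\infty$ and its stabilizer is generated by $\zeta\mapsto\zeta+1$. A free disc touching $\infty$ is a horizontal half-plane. It touches no second cusp, for otherwise it would be invariant under a loxodromic element, against (ii). So a face of $N$ is either a finite polygon with auxiliary vertices, or a \emph{punctured face}, spanned by a cusp and auxiliary vertices on a horizontal line. We call $\CV$ \emph{simple} if each such line carries only one orbit $z+\Z$.

Vertices are labelled equivariantly, cusps by their stabilizers in $\Gamma$. We write $\CV_k\to\CV$ if the following hold.
\begin{itemize}
\item The groups converge strongly, the limit sets converge, and each vertex of $\CV$ is the limit of the vertices with its label.
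\item For large $k$, each compact subset of $\Omega$ contains only vertices with labels in a fixed finite set.
\item The auxiliary vertices of each punctured face of $\CV$ remain on a horizontal line, and all other vertices stay on one side of it, at a distance bounded below.
\end{itemize}

Give the cusps height $1$ and the auxiliary vertices height $0$, and define cells as in section~\ref{s:poly}. For $\Omega=\emptyset$ this is the construction of \cite{EP}.

\begin{proposition}\label{p:cells}
\textup{(a)} The cells are finite polyhedra and decompose the interior of $N$ in a locally finite way. Every $3$-cell has a cusp among its vertices. A $2$-cell with three auxiliary vertices is a face of $N$.

\textup{(b)} Let $\CV_k\to\CV$. Let $R_k$ be $3$-cells of $\CV_k$ with a fixed cusp $\infty$ as a vertex and with another vertex at bounded $\zeta$. Then, along a subsequence, the labels of all $R_k$ belong to one cell of $\CV$.
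\end{proposition}

\begin{proof}
A supporting form $h$ is nonnegative on $\Lambda$, since cusps are dense there. Suppose it vanishes at $\xi\in\Lambda$, which cannot be a cusp. If $h$ changes sign on the sphere, the disc $h<0$ contradicts (ii). Otherwise $h$ is a multiple of $-\langle\xi,\cdot\rangle$. Let $x\in\mathbb H^3$ tend to $\xi$ along a ray in the hull of $\Lambda$. The inequality $-\langle\xi,v\rangle\le2\langle\xi,x\rangle\langle v,x\rangle$ and (i) give cusps $v$ with $h(v)\to0$, which is impossible. So $h>0$ on $\Lambda$.

By strong convergence, the cusp vectors of $\CV_k$ in a bounded set eventually have labels in a fixed finite set. It follows that
\begin{equation}\label{e:good}
\begin{gathered}
\text{if $h_k\to h$ and $h>0$ on $\Lambda$, then for large $k$}\\
\text{$h_k>w$ on $\CV_k$ outside a fixed finite set of labels.}
\end{gathered}
\end{equation}
In particular the convex set of supporting forms is locally a polyhedron. For $x$ inside $N$ the function $h\mapsto h(x)$ is proper on this set, locally uniformly in $x$, and $x$ lies in the cell of a minimizing form. This proves the first claim of (a). The other two hold because $h$ vanishes at the auxiliary vertices of its cell.

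For (b), rescale the pair (form of $R_k$, $1$) to a unit vector $(h_k,c_k)$, and pass to a limit $(h,c)$. If $c>0$, then $h/c$ is supporting and \eqref{e:good} applies. Suppose $c=0$. Write $h_k$ as the function $A_k|\zeta|^2+\Re(\bar B_k\zeta)+D_k$. Here $A_k\ge0$ is proportional to the value $c_k$ at $\infty$. At the other vertices of $R_k$ this function is $O(c_k)$, since the horoballs have bounded Euclidean diameters.

So $h$ is a nonzero affine function which has a zero and is nonnegative on a periodic set. We may assume $h=y_0-\Im\zeta$, and then $\CV$ has a punctured face on the upper side. On its line, $h_k\ge0$ at a set of points $z+\Z$, hence $h_k\ge-A_k/4$ on the whole line. Below the line, $\partial h_k/\partial\Im\zeta\le-1/2$ for large $k$. So $h_k$ is bounded away from zero at all vertices below the line. Then $R_k$ lies in a plane, a contradiction.
\end{proof}

For a constant sequence, (b) says that only finitely many $3$-cells at a cusp have a vertex in a given bounded set. For a quasi-Fuchsian group all vertices lie in a horizontal strip, so $N/\Gamma$ is a finite complex. From now on complexes are taken modulo $\Gamma$.

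\begin{proposition}\label{p:stab}
Let $\CV_k\to\CV$, and let $K$ be a finite complex of $3$-cells of $\CV$. For large $k$, every $2$-cell $F$ of $K$ has a subdivision $\sigma_F$ made of $2$-cells of $\CV_k$. For any choice of them, they enclose a complex $K_k$ of cells of $\CV_k$, and $J_{K_k}=J_K$. If $F\subset\partial N$, then $\sigma_F\subset\partial N_k$.
\end{proposition}

\begin{proof}
Let $P$ be a $3$-cell of $K$ with form $h_P$. The vertices of $\CV_k$ with the same labels span a polyhedron $P'$ with a regular subdivision. If a $3$-cell of $P'$ does not lie in a face of $P$, its form $h$ tends to $h_P$. Otherwise a normalized limit of $h-h_P$ would be nonnegative on $P$ and vanish on a set not contained in a face. By \eqref{e:good} these cells are cells of $\CV_k$. The boundary of their union provides the $\sigma_F$.

If $F\subset\partial N$, then $F$ has only auxiliary vertices or is a triangle in a punctured face. In both cases $\sigma_F\subset\partial N_k$. If $F$ is interior, any three of its vertices include a cusp. By Proposition~\ref{p:cells}(b), a $3$-cell of $\CV_k$ containing them has its labels in one of the two cells adjacent to $F$. If it lies on the side of $P$, it is therefore a cell of $P'$. Going inwards from any $\sigma_F$, we see that all enclosed cells of $P'$ are cells of $\CV_k$. Now apply Proposition~\ref{p:poly}(b) to each $P$.
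\end{proof}

\subsection{Long quasi-Fuchsian manifolds}\label{s:long}
Choose a path of marked hyperbolic surfaces $X_t$, $t\in\R$, with finite sets $Z_t\subset X_t$, such that $(X_{t+1},Z_{t+1})=\varphi(X_t,Z_t)$. We require that every point outside the standard cusp neighbourhoods is at distance less than $1/4$ from $Z_t$. For this, use two sufficiently dense sets, and keep one in place while the other moves to its image under $\varphi$. Then add in each cusp one point much deeper than all the others. The number of points can be taken as large as we like.

Let $\CV(s,t)$ be the quasi-Fuchsian group with lower and upper conformal boundaries $X_s$ and $X_t$, with the lifts of $Z_s$ and $Z_t$ as auxiliary vertices. Normalize the horoballs so that the parabolic generators translate by length one.

Condition (i) is clear. To check (ii), let a free disc touch $\Lambda$ at $\xi$, and put another limit point at infinity. By Koebe's theorem the hyperbolic density of $\Omega$ is at least $1/(2\operatorname{dist}(\cdot,\Lambda))$. So the disc contains the hyperbolic ball of radius $1/4$ about each point of its radius ending at $\xi$. This radius therefore stays in one cusp neighbourhood, and $\xi$ is that cusp. Next, a cusp neighbourhood embeds conformally in $\mathbb C/\Z$. By Koebe's distortion theorem its deep point is the highest vertex, by a margin independent of $s$ and $t$. So $\CV(s,t)$ is a simple configuration, continuous in $s$ and $t$.

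We use the following known facts on pseudo-Anosov iteration, see \cite{Th}, \cite[Chapter 3]{McM}, \cite{BCM} and \cite{MS}. If $s\to-\infty$ and $t\to\infty$ through integers, the groups converge strongly to the fibre group of $M_\varphi$. If one parameter is fixed, they converge strongly to a singly degenerate group without accidental parabolics, whose degenerate end is bi-Lipschitz to an end of the cyclic cover of $M_\varphi$. In both cases the limit sets converge.

The limit groups thus satisfy (i). The Riemann maps on a fixed side converge, and the arguments above apply to the limit. We obtain configurations $\CV(-\infty,t)$, $\CV(s,\infty)$ and $\CV^\infty=\CV(-\infty,\infty)$, and convergence holds in our sense. Note that $\CV(s+1,t+1)$ is $\CV(s,t)$ relabelled by $\varphi$.

The cells of $\CV^\infty$ form the lift of a finite decomposition of $M_\varphi$ to the cyclic cover. Give each $3$-cell an integer level, raised by one by $\varphi$. Let $K[i,j)$ consist of the cells with levels in $[i,j)$; its volume is $(j-i)V$. The \emph{cut} $j$ consists of the $2$-cells separating levels $<j$ from levels $\ge j$.

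By Proposition~\ref{p:stab} there is $j_0$ such that, for integer or infinite $s$ and $t$, the cells with levels between $s+j_0$ and $t-j_0$ are reproduced, in subdivided form, in $\CV(s,t)$. For $j\ge j_0$, let the \emph{cap} $K_j^+$ be the complement in $\CV(-\infty,0)$ of the copy of $K[-\infty,-j)$. Let $K^-_j$ be the complement in $\CV(0,\infty)$ of the copy of $K[j,\infty)$.

\begin{proposition}\label{p:caps}
The caps are finite. For fixed $j$ and large $n$, the weight $J_N$ of $\CV(0,n)$ is obtained by gluing the weights of $K_j^-$, $K[j,n-j)$ and $\varphi^nK_j^+$.
\end{proposition}
\begin{proof}
The cells at a cusp project to a tiling of a half-cylinder. The reproduced cells cover an unbounded part with compact frontier. So the other cells lie in a bounded part, and there are finitely many of them.

Apply Proposition~\ref{p:stab} to the caps, using $\CV(0,n)\to\CV(0,\infty)$ and $\CV(-n,0)\to\CV(-\infty,0)$. The inner boundaries of the perturbed caps subdivide the polygons of the two cuts. Use these subdivisions as the $\sigma_F$ when reproducing $K[j,n-j)$. The three pieces then fit face to face and cover $\partial N$ once, so together they form $N$.
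\end{proof}

\section{Matrix elements as state integrals}\label{s:mat}

\subsection{Fuchsian collars}
A configuration is \emph{Fuchsian} if the group is Fuchsian and the vertices are symmetric in the invariant plane. Conditions (i) and (ii) then hold for any choice of auxiliary orbits. The forms of Penner's canonical decomposition of the plane \cite{Pe} are positive on the whole sphere, so they are supporting. Hence the plane is a union of $2$-cells. The part of $N$ above it is the \emph{collar}.

For any complex write $\Psi_K=J_K\prod_{e\subset\partial K}e^{2\pi Q\ell_e}$. For the collar denote this function by $C(\ell_+,\ell)$. Here $\ell_+$ belongs to the outer boundary and $\ell$ to a triangulation $\tau$ of the plane. It lies in $\GS$ as a function of $\ell$, and flips define it for every $\tau$. All boundary edges at a cusp have angle $\pi$, so $C$ is gauge invariant at the cusps. Integrating over gauge transformations of $\ell$ alone, we get a Weyl symbol
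\[
\bar C(\ell_+)\in\GS(\TS_\tau).
\]
By Proposition~\ref{p:stab}, $C$ is locally constant on simple Fuchsian configurations, up to flips within outer faces.

\begin{proposition}\label{p:total}
For the collar of $\CV(0,0)$, no nonzero $u\in\GS'(\TS_\tau)$ annihilates all $\bar C(\ell_+)$. The same holds after any deformation through simple Fuchsian configurations.
\end{proposition}

\begin{proof}
Flips are invertible, so the property is invariant under such deformations. Consider two configurations with the same number of auxiliary orbits and with one very deep point in each cusp. They are connected by such a deformation: push these points deeper, then move everything else. So one example for each large number of orbits suffices.

Take $\Gamma\subset PSL(2,\Z)$ with $\tau$ lifting to the Farey triangulation, and take the Ford horoballs. Put auxiliary vertices at the centres of the triangles. In $\R^{2,1}\oplus\R$ the auxiliary vectors are $(y,\pm1)$ with $y\in\mathbb H^2$. Consider the forms $(y,t)\mapsto-a\langle y_0,y\rangle-a't$, where $y_0$ is the centre of a triangle or the midpoint of an edge. For suitable $a,a'>0$ they are supporting, and touch the cusps and upper centres nearest to $y_0$. So the collar has one tetrahedron for each triangle, spanned by it and its centre. It has one for each edge $e$, spanned by $e$ and the edge $e^*$ joining the two adjacent centres.

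Let $s$ denote the variables of the edges from centres to cusps. The weight $W$ of the collar is
\[
D_s(\ell)\,k_s(\ell+\ell^*),
\]
where $D_s$ is the product over triangles and $k_s$ the product over edges. By \eqref{e:wig} and \eqref{e:growth}, the reciprocal of the Fourier transform of $k_s$ is holomorphic and of at most exponential growth in a tube. So every coherent state $g(\ell)$ is a superposition of translates of $k_s$, with coefficient in $\GS$.

Regard $u$ as a gauge invariant functional on $\GS(\R^{E(\tau)})$. If it annihilates the collar, then $u(D_sg)=0$ for all $s$. The integral of $D_s$ over $s$, modulo gauge at the centres, is a positive constant. Hence $u(g)=0$ for all $g$, and $u=0$.

Now add one orbit $z'$ very deep in a cusp. The old cells persist, because their forms are nonpositive only on compact subsets of $\Omega$. Let $z_1,\dots,z_r,z_{r+1}=z_1+1$ be consecutive vertices of the old punctured face. For generic $z'$ and a suitable choice of $z_1$, the strip between the two horizontal lines has the Delaunay triangles $(z_i,z_{i+1},z')$ and $(z_1+1,z',z'+1)$. Their circumscribed discs are very large and dip arbitrarily little below the old line. So the cones from $\infty$ over these triangles are the new cells. In this order, the first is attached along one face and each later one along two faces. These operations are injective, so the property persists. Repeating the step gives the required examples.
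\end{proof}

\subsection{Circle patterns}
The next result adapts the variational principle of Bobenko and Springborn \cite{BS} to punctured faces.

\begin{proposition}\label{p:circle}
Take a component of $\partial N$ for one of the configurations $\CV(s,t)$, possibly singly degenerate. There is a Fuchsian configuration, unique up to isometry, whose upper boundary has the same labelled faces and the same dihedral angles. It is continuous under convergence of $\CV(s,t)$.
\end{proposition}
Here the horoballs are normalized as in section~\ref{s:long}.

\begin{proof}
The component gives a decomposition of $\Sigma$ into polygons and once-punctured monogons. Its exterior angles $\theta_e\in(0,\pi)$ add up to $2\pi$ at each vertex. We need a hyperbolic structure in which the faces are inscribed in circles, or horocycles, meeting at these angles. By the local Delaunay criterion their discs are then free of vertices.

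For a face $f$ of radius $r_f$ put $\rho_f=-\log\tanh(r_f/2)$, and put $\rho_f=0$ for punctured faces. The ends of an edge and the centres of the adjacent faces $f,f'$ span a kite. By Napier's analogies its half-angles at the centres satisfy
\[
\gamma_f\pm\gamma_{f'}=I_{\theta}'(\rho_f\pm\rho_{f'}),\qquad I_\theta(x)=\int_0^x2\arctan\Big(\cot\frac\theta2\tanh\frac y2\Big)dy .
\]
The kites glue to a complete surface exactly at a critical point of the strictly convex function
\[
\mathcal E(\rho)=\sum_e\big[I_{\theta_e}(\rho_f+\rho_{f'})+I_{\theta_e}(\rho_f-\rho_{f'})\big]-2\pi\sum_f\rho_f
\]
of the variables of the unpunctured faces. At a critical point these variables are positive, because $I'_\theta$ is odd and increasing. We have $I_\theta(x)=(\pi-\theta)|x|+O(1)$. So $\mathcal E$ is proper provided that
\begin{equation}\label{e:ineq}
\sum_{e\subset\bar A}(\pi-\theta_e)>\pi|A|
\end{equation}
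for every nonempty set $A$ of unpunctured faces with connected closure $\bar A$.

By the vertex condition, the difference of the two sides is at least $-\pi$ times the Euler characteristic of $\bar A$. This bound is strict unless $\bar A$ contains all edges, and then the Euler characteristic is negative. There remains the case of contractible $\bar A$. Lift it to $\partial N$ and put a non-parabolic limit point at infinity. All discs become bounded. Their Euclidean kites have positive half-angles, with sum $\pi-\theta_e$ for each edge and sum $\pi$ for each face of $A$. As $\bar A$ has a boundary edge, \eqref{e:ineq} follows.

For continuity we may assume that the nearby decompositions are one fixed refinement, with $\theta_e\to0$ on the added diagonals. The functions $\mathcal E$ converge, with $I_0(x)=\pi|x|$. The half-angles of the limiting pattern show that $0$ is a subgradient of the limit function at that pattern. On a diagonal, $\gamma_f+\gamma_{f'}=\pi$ and $|\gamma_f-\gamma_{f'}|<\pi$. Since the last inequality is strict, every minimizer has $\rho_f=\rho_{f'}$ across the diagonals, and so the minimizer is unique. By convexity the radii converge. The half-angles at the old edges then converge, and by the face equations so do those at the diagonals.
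\end{proof}

Let $C_+$ and $C_-$ be the collars obtained in this way from the upper and lower boundaries.

\begin{proposition}\label{p:main}
For the hull $N$ of $\CV(0,t)$, $t\ge0$,
\[
\Psi_N(\ell_+,\ell_-)=\int_{\R^{E(\tau)}}C_+(\ell_+,\ell)\,C_-(\ell_-,\ell)\,d\ell .
\]
\end{proposition}
\begin{proof}
The right side does not depend on $\tau$. Both sides transform by flips when the diagonals in the faces of $N$ are changed. By Propositions~\ref{p:stab} and~\ref{p:circle}, both are locally constant in $t$, up to such flips. For $t=0$ the hull is the union of the two collars.
\end{proof}

For large integers $t=n$, the collar $C_-$ is that of $\CV(0,\infty)$, and $C_+$ is that of $\CV(-\infty,0)$ relabelled by $\varphi^n$. From now on $C_\pm$ denote these two fixed collars. Proposition~\ref{p:total} applies to both. Let $B_n(\ell_+,\ell_-)$ be the integral of $\Psi_N$ over the gauge transformations of $\ell_+$ at the cusps. Then, for large $n$,
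\begin{equation}\label{e:B}
B_n(\ell_+,\ell_-)=\int_{\TS_\tau}\bar C_+(\ell_+)\;\oF_\varphi^n\bar C_-(\ell_-).
\end{equation}
If conventions give $\varphi^{-1}$ here, use $\varphi^{-1}$ in section~\ref{s:long}; the mapping torus is the same.

Since $\oF_\varphi$ is conjugation by $\oU_\varphi$, the right side of \eqref{e:B} is a matrix element of $(\oM\otimes\overline{\oM})^n$. The eigenvectors of this operator and of its transpose, for nonzero eigenvalues, are finite sums of products of resonant states. So they define nonzero elements of $\GS'(\TS_\tau)$. By Propositions~\ref{p:mult} and~\ref{p:total},
\begin{equation}\label{e:prod}
\text{the numbers occurring in $B$, with multiplicities, are the products }\lambda_i\bar\lambda_j .
\end{equation}

\subsection{The transfer operator}\label{s:transfer}
Let $E$ be the edge set of a triangulated cut. In the half of $\CV^\infty$ on either side of it, the link of a cusp has one unbounded component, and possibly some bounded ones near the cut. Let $G_<$ and $G_>$ be the images in $\R^E/\text{gauge}$ of the spaces $G(K)$ of the lower and upper halves. They come from the bounded components. They meet trivially, since the full links are connected. Choose a splitting
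\[
\R^E/\text{gauge}=Y\oplus G_<\oplus G_> .
\]

Fix a large $m$ and let $n\ge m$. Integrate $W_{K[0,n)}$ over the gauge transformations of one of its two cuts. The result is independent of $G_>$ at the lower cut and of $G_<$ at the upper cut, and lies in $\GS$ in the remaining variables. Integrating out the two other summands leaves a kernel $\oT_n\in\GS(Y\times Y)$. By Fubini's theorem the $\oT_n$ form a semigroup on $L^2(Y)$. A cut has finitely many triangulations, and the corresponding semigroups are conjugate by flips.

The copy in $\CV(-\infty,0)$ of the block between the cuts $-j-m$ and $-j$ has the same function $J$, but slightly different angles. So its weight $W$ gives the operator
\begin{equation}\label{e:tilt}
e^{\beta_j}\,\oT_m\,e^{-\beta_{j+m}} .
\end{equation}
Here $\beta_j$ is the linear form given by the change of the angles along the cut $-j$, and $\beta_j\to0$ as $j\to\infty$. It is a form on $Y$, because in a flat cylinder the sum of the boundary angles of each link component is determined by its topology.

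For large $j$, define a kernel $\oA_j^+(\ell_+,y)$ from the cap $K_j^+$ in the same way, using the angles of $\CV^\infty$ along the cut. It is obtained by composing the weight of $K^+_{j-m}$, taken with its own angles, with $e^{\beta_{j-m}}\oT_m$. Since $\oT_m$ decays exponentially, $\oA_j^+(\ell_+,\cdot)$ lies in $\GS(Y)$ once $j$ is large, depending on $b$. Define $\oA_j^-$ likewise. For large $n$, Proposition~\ref{p:caps} gives
\begin{equation}\label{e:BT}
B_n(\ell_+,\ell_-)=\langle\oA_j^+(\ell_+),\ \oT_{n-2j}\,\oA_j^-(\ell_-)\rangle .
\end{equation}
By \eqref{e:prod} and Proposition~\ref{p:mult}, the products $\lambda_i\bar\lambda_j$ are among the eigenvalues of $\oT$, counted with multiplicity.

\section{The quasi-classical limit}\label{s:limit}

\subsection{Gaussian weights}
For a complex $K$ with horoballs, let $l_e$ be the logarithms of the $\lambda$-lengths. The \emph{normalized weight} is
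\[
\widehat W_K(y)=e^{\Vol(K)/\pi b^2}\,W_K\big(l/2\pi b+y\big).
\]

\begin{proposition}\label{p:gauss}
In the setting of Proposition~\textup{\ref{p:poly}(b)}, let $b\to0$ and $P'\to P$ at arbitrary rates, with $\sigma$ fixed. Then $\widehat W_K$ converges, in the Schwartz space modulo gauge, to $ce^{-q(y)}$. The constant $c>0$ and the positive definite form $q$ depend only on $P$ and $\sigma$. Each $y$ is the variation $\delta l$ under an infinitesimal motion of the vertices of $P$ and their horoballs, and for this motion $\partial q/\partial y_e=4\pi\,\delta\alpha_e$.
\end{proposition}

\begin{proof}
Consider one tetrahedron. Let $x^0,\eta^0$ be the values of $x,\eta$ at $l/2\pi b$. Put $\theta=\pi-\alpha_1$ and $z=2\pi bx^0+i\theta$. The link of a vertex is a Euclidean triangle with sides proportional to $e^{2\pi bu_j}$, so
\begin{equation}\label{e:shape}
\log(1+e^z)=2\pi b\eta^0+i\alpha_2,\qquad \Im\Li_2(-e^z)+\alpha_2\Re z=-\Vol(\Delta).
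\end{equation}
The normalized weight is the Wigner function of
\[
\hat\psi(x)=e^{\Vol(\Delta)/2\pi b^2-2\pi i\eta^0x}\,\psi(x^0+x).
\]
By \eqref{e:qc} and \eqref{e:shape}, $|\hat\psi(0)|$ has a positive limit and $(\log\hat\psi)'(0)\to0$. Also $(\log\hat\psi)''$ is uniformly bounded with all its derivatives, and tends locally uniformly to $2\pi i\kappa$, where $\kappa=e^z/(1+e^z)$. Finally, $\log|\hat\psi|$ is concave up to an error $O(b^2)$.

If the limiting tetrahedron is not flat, then $\Im\kappa>0$. Concavity gives uniform exponential decay, so up to a phase $\hat\psi$ tends to a multiple of $e^{i\pi\kappa x^2}$ in the Schwartz space. The Wigner function of the limit has
\[
q=2\pi x^2\,\Im\kappa+2\pi(\eta-x\Re\kappa)^2/\Im\kappa .
\]
The linearization of \eqref{e:shape} is $\eta+i\,\delta\alpha_2=\kappa(x-i\,\delta\alpha_1)$, and it gives the formula for the gradient.

If the tetrahedron is thin, then $\theta\to0$; we allow $\theta=0$. The concave function has slope $O(b\theta)$ at $0$, and second derivative at most a negative multiple of $\theta$ on $[-1,1]$. So $\hat\psi$ is uniformly bounded, with derivatives of polynomial growth. The multiplier in \eqref{e:wig} therefore converges as an operator on the Schwartz space. The limit is a positive multiple of the substitution $\eta=\kappa x$, which is the linearized Ptolemy relation.

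Now refine $K$ to a regular triangulation, fixed along a subsequence. Attach the tetrahedra in the order of section~\ref{s:poly}, and pass to $\sigma$ by flat flips. Each step preserves convergence to a positive Gaussian. The limit does not depend on the rate at which $b\to0$. For fixed $b$ we have $\widehat W_K\to\widehat W_{P,\sigma}$, by Proposition~\ref{p:poly}. Letting $b\to0$ slowly shows that the limit is the same as for $P$ itself.

For a triangulation of $P$, the form $q$ is the minimum over the interior variables of the sum of the tetrahedral forms. At the minimum the interior angle sums do not vary, so the variation comes from a motion of the vertices, and the gradient formula holds. A flip in a face adds the angle variations of a flat tetrahedron. These are proportional to $(-e^{l_e+l_{e'}},e^{l_1+l_3},e^{l_2+l_4})$, which is conormal to the Ptolemy relation. So the formula holds for every $\sigma$.
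\end{proof}

Let $\widehat\oT_n$ be the normalized transfer operator, a translate of $e^{nV/\pi b^2}\oT_n$. Its kernel tends in the Schwartz space to a positive Gaussian kernel $\oT^0_n$.

By Jentzsch's theorem $\oT_m^0$ has a simple dominant eigenvalue $\mu_0^m$, with $\mu_0>0$. The eigenfunction $f_0$ is a centred Gaussian, being a limit of normalized iterates of one. For a polynomial $p$,
\[
\oT_n^0(f_0p)=\mu_0^nf_0\cdot(p\circ D_n+\text{terms of lower degree}),
\]
where the $D_n$ form a semigroup of real linear maps of $Y$. The functions $f_0p$ are dense. So the eigenvalues of $\oT^0$ are $\mu_0\prod_i\kappa_i^{k_i}$ with $k_i\ge0$, where the $\kappa_i$ are the eigenvalues of $D$. Dominance gives $|\kappa_i|<1$. The sum of the eigenvalues is
\begin{equation}\label{e:sum}
\mu_0\prod_i(1-\kappa_i)^{-1}>0 .
\end{equation}

\subsection{The caps see the large eigenvalues}
It remains to show that no large eigenvalue of $\widehat\oT$ is missing from \eqref{e:BT}. We treat the upper cap; the lower one is symmetric.

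Fix a large $j_1$. Let $\widehat\oA_i$ be the operator on $L^2(Y)$ given by the normalized weight of $K^+_{j_1+im}$, in the geometry of $\CV(-\infty,0)$. Let $\oR_i$ be the normalized operator \eqref{e:tilt} of the next block, so that $\widehat\oA_{i+1}=\widehat\oA_i\oR_i$. By Proposition~\ref{p:gauss}, for fixed $i$ these operators converge in norm to Gaussian operators $\oA_i^0$ and $\oR_i^0$. If $b\to0$ and $i\to\infty$ together, then $\oR_i\to\oT^0_m$, up to the unitary substitutions relating the triangulations of a cut.

\begin{proposition}\label{p:inj}
For each $i$ there is $i'>i$ such that $\oA_i^0$ is injective on the range of $\oR_i^0\cdots\oR^0_{i'-1}$.
\end{proposition}

\begin{proof}
Up to constants, write the two kernels as
\[
e^{-q_1(y_0,y_1)},\qquad e^{-q_2(y_1)-2\langle Ly_1,y_2\rangle-q_3(y_2)} .
\]
Here $y_0$ belongs to $\partial N$, modulo gauge, and $y_1,y_2\in Y$ belong to the two cuts. Write $q_1+q_2=\langle Hy_1,y_1\rangle+2\langle Ry_0,y_1\rangle+q_1(y_0,0)$.

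A function in the range has the form $e^{-q_2(y_1)}f(Ly_1)$. Its image under $\oA_i^0$ is, up to a nonzero factor, the Gaussian average of $f(Ly_1)$ with mean $y_1=-H^{-1}Ry_0$. If $LH^{-1}R$ has the same range as $L$, injectivity follows from uniqueness for the Laplace transform. Otherwise there is $y_2$ for which $y_1=-H^{-1}L^ty_2$ is nonzero and $R^ty_1=0$. At $(0,y_1,y_2)$ the total exponent is then stationary in both $y_0$ and $y_1$. We show that this forces $y_1=0$ when $i'$ is large.

Lift this point to a variation $y$ of all edges of the larger cap, minimizing the sum of the forms $q$. After a gauge transformation $y=0$ on $\partial N$. By Proposition~\ref{p:gauss}, the total angle does not vary at any edge outside the last cut, including the edges of $\partial N$.

Pass to the universal cover. Each cell has a motion of its vertices, defined up to an infinitesimal isometry. Along a gallery of adjacent cells these motions can be matched. The result is unchanged when the gallery is moved across an edge outside the last cut. Lengths and angles of $\partial N$ do not vary, so we may start from any boundary face with its vertices at rest.

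The hull is simply connected and its boundary is connected. So any two galleries from $\partial N$ to a cell $P$ are homotopic. Every vertex $v$ of $P$ is a vertex of $\partial N$ and has a connected link. A gallery within that link gives $v$ velocity zero. Modulo $\Gamma$, finitely many such galleries and homotopies serve all cells of the smaller cap. They avoid the last cut when $i'$ is large. Then all vertices of these cells are at rest, and $y$ is pure gauge on each of them. Thus $y_1=0$ in $Y$.
\end{proof}

\begin{proposition}\label{p:see}
Let $\delta>0$. For small $b$, no eigenvector of $\oT$ with eigenvalue of modulus at least $\delta e^{-V/\pi b^2}$ is annihilated by $\oA_j^+$, for large $j\in j_1+m\Z$.
\end{proposition}

\begin{proof}
Suppose there are such eigenvectors $u$ for a sequence $b\to0$. Each lies in $\GS$. For fixed $b$, the norms of $e^{\beta_j}u$ tend to that of $u$, and the volumes of the blocks tend to $mV$. So for large $i$, by \eqref{e:tilt}, suitable multiples of translates of $e^{\beta_{j_1+im}}u$ form a sequence $u_i$ with
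\[
u_i=\oR_iu_{i+1},\qquad \widehat\oA_iu_i=0,\qquad 0<\lim_{i\to\infty}\|u_i\|^{1/i}\le\delta^{-m}.
\]
Extend it to all $i\ge0$ by the first relation; the second remains true.

Fix $0<r<\delta^m$ which is not the modulus of an eigenvalue of $\oT_m^0$. The sequence $r^i\|u_i\|$ attains its maximum at some index $i_*$. Normalize so that $\|u_{i_*}\|=1$; then $\|u_{i_*+k}\|\le r^{-k}$.

Suppose $i_*$ is constant along a subsequence. By compactness $u_{i_*}$ has a limit point. It is a unit vector killed by $\oA^0_{i_*}$ and lying in the range of every product $\oR^0_{i_*}\cdots\oR^0_{i'-1}$. This contradicts Proposition~\ref{p:inj}.

Suppose $i_*\to\infty$. A diagonal argument gives vectors $v_k$, $k\in\Z$, with $v_k=\oT_m^0v_{k+1}$, $\|v_k\|\le r^{-k}$ and $\|v_0\|=1$. Split the spectrum of $\oT^0_m$ along the circle of radius $r$. Letting $k\to+\infty$ shows that the inner component of $v_0$ vanishes. Letting $k\to-\infty$ shows that the outer component vanishes. This is again a contradiction.
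\end{proof}

\subsection{Proof of Theorem~\ref{th:vol}}
By section~\ref{s:transfer}, the numbers $e^{V/\pi b^2}\lambda_i\bar\lambda_j$ form a subfamily of the eigenvalues $\mu$ of $\widehat\oT$. Fix $\delta>0$. By Propositions~\ref{p:see} and~\ref{p:mult}, for small $b$ this subfamily contains all eigenvalues with $|\mu|\ge\delta$, with their multiplicities.

The kernels of $\widehat\oT_m$ are bounded in the Schwartz space. So their singular values, and by Weyl's inequality their eigenvalues, decrease faster than any power of the index, uniformly in $b$. Hence $\sum_{|\mu|<\delta}|\mu|\to0$ as $\delta\to0$, uniformly in $b$. Since $\widehat\oT_m$ and $\widehat\oT_{m+1}$ converge in norm, the eigenvalues of $\widehat\oT$ converge to those of $\oT^0$, with multiplicities. Therefore
\[
e^{V/\pi b^2}|\Tr\oU_\varphi|^2=\sum_{i,j}e^{V/\pi b^2}\lambda_i\bar\lambda_j
\]
tends to the positive number \eqref{e:sum}.

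The eigenvalue $\mu_0$ is simple and dominant. So for small $b$ exactly one product $\lambda_i\bar\lambda_j$ has the largest modulus. It is $|\lambda_0|^2$ for a unique and simple largest resonance, and $e^{V/\pi b^2}|\lambda_0|^2\to\mu_0$. \qed

\section{Conclusion}

A pseudo-Anosov map has a trace and a discrete spectrum of resonances in quantum Teichm\"uller theory, for real $b$ and for $|b|=1$ (Theorem~\ref{th:res}). In the limit $b\to0$ both determine the hyperbolic volume of the mapping torus (Theorem~\ref{th:vol}). The volume thus appears as the decay rate of the matrix elements of $\oU_\varphi^n$, in a representation built from two-dimensional data alone.

We have not identified the constant \eqref{e:sum}, which \cite{TY2} suggests is given by a Reidemeister torsion. The phase of the trace should contain the Chern--Simons invariant, and studying it requires a lift of the projective representation. Closed surfaces are not treated, since the edges of our decompositions end at the cusps.

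\end{document}
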